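\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{pro}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}
\newtheorem{rem}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\W}{\mathcal{W}}
\newcommand{\va}{\mathbf{a}}
\newcommand{\vb}{\mathbf{b}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\al}{\boldsymbol{\alpha}}
\newcommand{\be}{\boldsymbol{\beta}}
\newcommand{\vP}{\mathbf{P}}
\newcommand{\0}{\mathbf{0}}
\newcommand{\ov}{\overline}

\title{A Polynomial Approach to the Direction Problem and a Classification of Sets with Few Directions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
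We classify the finite point sets, of any size and over any field, which determine few directions. If a non-collinear set $U$ determines at most $|U|/4+1$ directions, then these directions form exactly the linear set of the $q$-system spanned by $U-U$ over some finite subfield $\Fq$. In characteristic $p\geq 5$ the constant $4$ can be replaced by $2+3/p$, and no constant below $2$ works. We deduce a sharp lower bound on the number of directions in finite planes and a sharp sum-product estimate for $(A-A)/(A-A)$ in every field.
\end{abstract}

\section{Introduction}\label{sec:1}
In his book \cite{Red73}, R\'edei studied the number $N$ of directions determined by a set $U$ of $Q$ points in the plane $\F_Q^2$. This work was completed by Blokhuis, Ball, Brouwer, Storme and Sz\H{o}nyi \cite{BBBSS99} and by Ball \cite{Bal03}, apart from one binary case recently settled by Sziklai \cite{Szi26a}. The outcome is a structure theorem: if $N<(Q+3)/2$, then $U$ is a coset of a vector space over a subfield.

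These proofs need the number of points to be the order of the field. Sz\H{o}nyi \cite{Szo99} removed this restriction for prime fields. For the other finite fields the problem was taken up by Fancsali, Sziklai and Tak\'ats \cite{FST13} and later by Dona \cite{Don21}, and Cartesian products were treated in \cite{DSW21,Yip21}. These works give lower bounds on $N$. To our knowledge, no structure theorem is known when $U$ is much smaller than the field. The theory of small blocking sets \cite{Szi08,Szi26b} does not cover this case, because $U$ together with its directions then no longer blocks all the lines.

We prove such a theorem for all fields, all dimensions and all sizes of $U$. For a field of characteristic $p$ put
\[
\gamma_0=2,\qquad \gamma_2=3,\qquad \gamma_3=4,\qquad \gamma_p=2+\frac{3}{p}\quad (p\geq 5).
\]
Suppose that $U$ is not collinear and that $|U|\geq\gamma_p(N-1)$. Our main result, Theorem \ref{thm:main}, gives a finite subfield $\Fq$ such that the $\Fq$-span $X$ of $U-U$ determines exactly the same directions as $U$, and
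\[
\frac{|X|}{q}+1\leq N\leq \frac{|X|-1}{q-1}.
\]
The statement is false for every constant smaller than $2$, so $\gamma_p$ is asymptotically optimal as $p$ grows. We do not determine the best constant for a fixed $p>0$.

Our argument can be phrased in the language of Randrianarisoa \cite{Ran20}. In the Hamming metric a code corresponds to the set of columns of a generator matrix, and in the rank metric it corresponds to their $\Fq$-span, which is called a $q$-system. We take the points of $U$ as columns. Having few directions puts the resulting code inside a Reed--Solomon code of small dimension. The main step shows that it even lies in a Gabidulin code \cite{Gab85}, so that the information on the columns passes to their $q$-system.

Our polynomial is a field-independent version of the one used in \cite{Szo99,FST13}. The plan of proving that such a polynomial is additive by differentiating it comes from \cite{BBBSS99,Bal03}. We also use Kronecker's substitution, and Hasse derivatives in the manner of St\"ohr and Voloch \cite{SV86}.

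In Section \ref{sec:2}, we recall what is known in finite planes. In Section \ref{sec:3}, we relate directions to $q$-systems and we reduce the problem to the plane. In Section \ref{sec:4}, we introduce the interpolation polynomial, and in Section \ref{sec:5} we prove that it is additive. In Section \ref{sec:6}, we obtain the classification. In Section \ref{sec:7}, we give three applications.

The following notation is used throughout.
\begin{itemize}
\item $\F$ is an arbitrary field, $p$ is its characteristic and $\ov{\F}$ is an algebraic closure.
\item For $U\subset\F^k$, the set of directions of $U$ is
\[
D(U)=\{\langle u-u'\rangle_{\F}\colon u,u'\in U,\ u\neq u'\}\subset PG(k-1,\F).
\]
\item Products, powers and roots of words are taken coordinatewise. For a polynomial $g$ and a word $\x=(x_i)$, we write $g(\x)=(g(x_i))$.
\item $\partial_Y^{(j)}g$ is the $j$-th Hasse derivative, i.e.\ the coefficient of $\epsilon^j$ in $g(Y+\epsilon)$, and $\partial_Y=\partial_Y^{(1)}$.
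\item $\deg$ is the degree in the variable $T$. A polynomial in $T$ is \emph{additive} if all its exponents are among $1,p,p^2,\dots$.
\item A vector of polynomials is \emph{primitive} if its entries have no common factor.
\end{itemize}

\section{Directions in finite planes}\label{sec:2}
We first recall the results which we want to extend. They are given for comparison and our proofs do not use them. In this section $U\subset\F_Q^2$ is not collinear and $N=|D(U)|$.

\begin{thm}[\cite{BBBSS99,Bal03,Szi26a}]\label{thm:ball}
If $|U|=Q$ and $N<(Q+3)/2$, then $U$ is a coset of an $\Fq$-subspace for a subfield $\Fq$ such that $Q/q+1\leq N\leq (Q-1)/(q-1)$.
\end{thm}

\begin{thm}[\cite{Szo99}]
If $Q$ is prime and $|U|\leq Q$, then $N\geq(|U|+3)/2$.
\end{thm}

For general $Q$, it is shown in \cite{FST13} that $N\geq(|U|-1)/(t+1)+2$. Here $t$ is a power of $p$ which is read from an auxiliary polynomial, and no linearity is deduced. Dona \cite{Don21} derived from this bound that $N>|U|/\sqrt{Q}$ whenever $|U|\leq Q$.

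The following classical example of Megyesi (see \cite{Red73}) limits what one can hope for.

\begin{rem}\label{rem:triangle}
Let $H$ be a finite subgroup of $\F^*$ such that $H\cup\{0\}$ is not a field. Let $U$ consist of $(0,0)$ and the points $(h,0)$ and $(0,h)$ with $h\in H$. Then $|U|=2|H|+1$ and $N=|H|+2$, so $|U|=2(N-1)-1$. The group generated by $U$ contains all the vectors $(h-h',-1)$, and therefore it determines more directions than $U$.
\end{rem}

\section{$q$-Systems and linear sets}\label{sec:3}
We use the notion of \cite{Ran20} over an arbitrary field, without asking that the system spans the ambient space.

\begin{defn}[$q$-System]
Let $\Fq$ be a finite subfield of $\F$. A $q$-system of dimension $n$ is an $n$-dimensional $\Fq$-subspace $X$ of $\F^k$. Its linear set is $L_X=\{\langle u\rangle_{\F}\colon u\in X\setminus\{\0\}\}=D(X)$.
\end{defn}

Dense subsets of $q$-systems give sets with few directions.

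\begin{pro}\label{pro:dense}
Let $X$ be a $q$-system of dimension $n$. If $U$ lies in a coset of $X$ and $|U|>q^{n-1}$, then $D(U)=L_X$.
\end{pro}
\begin{proof}
For a non-zero $u\in X$, the coset is a union of $q^{n-1}$ cosets of $\Fq u$. One of them contains two points of $U$.
\end{proof}

To go in the other direction, we need to bound the dimension of the $q$-system spanned by a set. By \cite[Section 3]{Ran20}, this is the dimension of the rank support of the corresponding code, in the sense of \cite{JP17}. We need the following form of this fact.

\begin{pro}\label{pro:support}
Let $K\supset\Fq$ be algebraically closed and let $\W$ be a $K$-subspace of $K^M$ which is closed under taking $q$-th roots. If the rows of a matrix $\mathbf{G}$ lie in $\W$, then the $\Fq$-span of its columns has dimension at most $\dim_K\W$.
\end{pro}
\begin{proof}
Let $\mathbf{B}$ be the generator matrix of $\W$ in reduced echelon form. Taking $q$-th roots of its entries gives another such matrix, so $\mathbf{B}$ has its entries in $\Fq$. If $\mathbf{G}=\mathbf{A}\mathbf{B}$, then the columns of $\mathbf{G}$ are $\Fq$-combinations of the columns of $\mathbf{A}$.
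\end{proof}

It is enough to work in a plane.

\begin{pro}\label{pro:plane}
There are an algebraically closed field $K\supset\ov{\F}$ and an $\ov{\F}$-linear map $\pi\colon\ov{\F}^k\to K^2$ with the following properties. The second coordinate of $\pi$ is injective, and any two $\ov{\F}$-independent vectors have $K$-independent images.
\end{pro}
\begin{proof}
Let $K$ be an algebraic closure of $\ov{\F}(z_1,\dots,z_{2k})$, where the $z_j$ are indeterminates, and put $\pi(u)=(\sum_j z_ju_j,\sum_j z_{k+j}u_j)$. The coefficients of the polynomial $\det(\pi(u),\pi(u'))$ are the $2\times2$ minors of $(u,u')$.
\end{proof}

\section{The interpolation polynomial}\label{sec:4}
From now until Theorem \ref{thm:main}, $K$ is algebraically closed of characteristic $p$ and
\[
U=\{(a_i,b_i)\colon 1\leq i\leq M\}\subset K^2
\]
is a non-collinear set which contains $(0,0)$ and whose second coordinates $b_i$ are distinct. We identify the direction of $(a,b)$, $b\neq0$, with $-a/b$. Thus $D(U)$ is the set of $y\in K$ for which two of the values $a_i+yb_i$ coincide. We put $N=|D(U)|$.

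Let $E=K(Y)$, where $Y$ is an indeterminate. The words $\va=(a_i)$ and $\vb=(b_i)$ generate a code whose generic codeword is
\[
\x=\va+Y\vb\in E^M.
\]
The entries of $\x$ are distinct. Hence for each $\vv\in E^M$ there is a unique $f_{\vv}\in E[T]$ of degree less than $M$ with $f_{\vv}(\x)=\vv$.

\begin{defn}[Interpolation polynomial]
The interpolation polynomial of $U$ is $f=f_{\vb}=\sum_j f_jT^j$. Its degree is denoted by $d$.
\end{defn}

If $U\subset\F_Q^2$, then $T+(Y^Q-Y)f$ is the remainder of $T^Q$ modulo the R\'edei polynomial $\prod_i(T-x_i)$. This is the link with \cite{Szo99,FST13}.

\begin{lem}\label{lem:degree}
Each $f_j$ has at most simple poles, all of them in $D(U)$. At $Y=\infty$ we have $f_1=Y^{-1}+O(Y^{-2})$, and $f_j=O(Y^{-j-1})$ for $j\neq1$. Moreover $2\leq d\leq N-1$.
\end{lem}
\begin{proof}
By Lagrange's formula, the $f_j$ are regular at each $y\in K\setminus D(U)$. Let $y\in D(U)$ and let $\mathcal{O}\subset E$ be the local ring at $y$. For each value $z$ taken by $a_i+yb_i$, let $R_z$ be the product of the $T-x_i$ over the indices $i$ giving this value. The resultant of two different $R_z$ is a unit of $\mathcal{O}$. By the Chinese remainder theorem, there is $h\in\mathcal{O}[T]$ of degree less than $M$ with $h\equiv z \pmod{R_z}$ for all $z$. Then $h(\x)=\va+y\vb$, so $(Y-y)f=T-h\in\mathcal{O}[T]$.

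In the local ring at infinity, the differences of the elements $x_i/Y=b_i+a_i/Y$ are units. So there is a polynomial $h$ over this ring, of degree less than $M$, with $h(\x/Y)=\va$. Then $Yf=T-h(T/Y)$, which gives the expansions.

In particular $f_1\neq0$. If $d=1$, then $\vb=f_0+f_1(\va+Y\vb)$ is a non-trivial linear relation between $\va$, $\vb$ and the all-one word, and $U$ is collinear. Hence $d\geq2$. Now $f_d$ has a zero of order at least $d+1$ and at most $N$ poles, so $d+1\leq N$.
\end{proof}

From now on we also assume that $M\geq\gamma_p(N-1)$. By Lemma \ref{lem:degree},
\begin{equation}\label{eq:hyp}
M\geq\gamma_p\,d\geq 2d.
\end{equation}
For every $h\in E[T]$, the chain rule gives
\begin{equation}\label{eq:chain}
\frac{\mathrm{d}}{\mathrm{d}Y}\,h(\x)=(\partial_Yh+f\,\partial_Th)(\x).
\end{equation}

\begin{lem}\label{lem:first}
We have $p>0$ and $f-f_1T\in E[T^p]$.
\end{lem}
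\begin{proof}
The word $f(\x)=\vb$ does not depend on $Y$. By \eqref{eq:chain}, the polynomial $\partial_Yf+f\,\partial_Tf$ has $M$ roots. Its degree is less than $2d$, so it is zero. Since $\deg\partial_Yf\leq d$, it follows that $\partial_Tf=f_1$. As $d\geq 2$, this is impossible in characteristic zero.
\end{proof}

\begin{lem}\label{lem:root}
Let $r$ be a power of $p$. Suppose that $\vv-\kappa\vb=\chi(\x)$, where $\vv\in K^M$, $\kappa\in E$, $\chi\in E[T^r]$ and $\deg\chi\leq d$. Then $\kappa$ is an $r$-th power in $E$ and $\chi$ is an $r$-th power in $E[T]$.
\end{lem}
\begin{proof}
Suppose that $\kappa=\mu^s$ and $\chi=\eta^s$, where $1\leq s<r$ is a power of $p$. Then $\partial_T\eta=0$ and $\vv^{1/s}-\mu\vb^{1/s}=\eta(\x)$. We differentiate this relation and raise the result to the power $s$. Since $d<M$, we obtain the polynomial identity $-(\partial_Y\mu)^sf=(\partial_Y\eta)^s$. Its right hand side has no linear term, while $f_1\neq0$. So $\partial_Y\mu=0$ and $\partial_Y\eta=0$. Hence $\mu$ and $\eta$ are $p$-th powers, and we conclude by induction on $s$.
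\end{proof}

Let $t\geq p$ be the largest power of $p$ such that $T-f/f_1\in E[T^t]$, and put
\[
\delta=d/t,\qquad \al=\va^{1/t},\qquad\be=\vb^{1/t}.
\]
We have $\va-(1/f_1-Y)\vb=(T-f/f_1)(\x)$. By Lemma \ref{lem:root} there are $\lambda\in E$ and $\psi\in E[T]$ with
\begin{equation}\label{eq:psi}
\al-\lambda\be=\psi(\x),\qquad \psi^t=T-f/f_1,\qquad\deg\psi=\delta,\qquad\partial_T\psi\neq0.
\end{equation}

\begin{lem}\label{lem:g}
The polynomial $g=f_{\be}$ satisfies $d\leq\deg g<d+\delta$. Furthermore $4\delta\leq d$ and $2d+3\delta\leq M$. If $p=3$, then $3d+4\delta\leq M$.
\end{lem}
\begin{proof}
Differentiating \eqref{eq:psi} gives $-(\partial_Y\lambda)\be=(\partial_Y\psi+f\,\partial_T\psi)(\x)$. The degree of the polynomial on the right is at least $d$ and less than $d+\delta<M$. So $\partial_Y\lambda\neq0$ and the first claim follows.

The non-zero polynomial $g^t-f$ has $M$ roots, so $M<(t+1)d$. By \eqref{eq:hyp}, we get $t\geq4$ if $p=2$ and $t\geq9$ if $p=3$. In the other cases $t\geq p\geq5$. The inequalities now follow from \eqref{eq:hyp}.
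\end{proof}

The next two lemmas are our tools for the following section. We write $\vP=(\al,\be,1)$, so that $H(\x)\cdot\vP=H_1(\x)\al+H_2(\x)\be+H_3(\x)$ for $H\in E[T]^3$.

\begin{lem}\label{lem:quad}
\begin{enumerate}
\item Let $A_j\in E[T]$ with $\deg A_j\leq(3-j)\delta$ for $j=0,1,2$. If $A_2(\x)\be^2+A_1(\x)\be+A_0(\x)=\0$, then $A_0=A_1=A_2=0$.
\item Let $H\in E[T]^3$ have entries of degree at most $2\delta$. If $H(\x)\cdot\vP=\0$, then $H=H_1\,(1,-\lambda,-\psi)$.
\end{enumerate}
\end{lem}
\begin{proof}
The polynomial $A_2g^2+A_1g+A_0$ has $M$ roots and degree less than $2d+3\delta$, so it is zero. All the $A_j$ have degree at most $3\delta<\deg g$, so they are zero. For the second part, we substitute $\al=\lambda\be+\psi(\x)$ and apply the first part with $A_2=0$, $A_1=\lambda H_1+H_2$ and $A_0=\psi H_1+H_3$.
\end{proof}

\begin{lem}\label{lem:small}
Let $s$ be a power of $p$. There are no $A,C\in E[T]$ of degree at most $\delta$ with $A\neq0$ and $A(\x)\vb^s=C(\x)$.
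\end{lem}
\begin{proof}
Suppose that they exist. At the $M-\delta$ or more points $x_i$ where $A$ does not vanish, $C/A$ takes the distinct values $b_i^s\in K$. In particular $C/A\notin K$. So $C/A=\rho^{p^j}$ for some $j\geq0$ and some $\rho\in K(T,Y)$ which is not a $p$-th power. Write $\rho=C_1/A_1$ in lowest terms in $E[T]$. Both degrees are at most $\delta$, and $\rho(x_i)\in K$ at the same points. Differentiating, we see that the polynomial
\[
A_1^2\,\partial_Y\rho+f\cdot A_1^2\,\partial_T\rho
\]
has at least $M-\delta$ roots. Its degree is at most $d+2\delta<M-\delta$, so it is zero. Its first term has degree at most $2\delta<d$. Hence $\partial_T\rho=\partial_Y\rho=0$ and $\rho$ is a $p$-th power, a contradiction.
\end{proof}

\section{Additivity of the interpolation polynomial}\label{sec:5}
Higher derivatives of \eqref{eq:psi} contain high powers of $\vb$, to which Lemma \ref{lem:quad} does not apply. To avoid them, we replace the Frobenius powers of $T$ and $Y$ by independent variables, one pair at a time. Only derivatives of order at most two are then needed.

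Let $s_0<\dots<s_l$ be powers of $p$ and let $R_l=K[T_0,Y_0,\dots,T_l,Y_l]$. For $h\in R_l$, we denote by $\ov{h}\in K[T,Y]$ the result of the substitution $T_j=T^{s_j}$, $Y_j=Y^{s_j}$. The uniqueness of mixed radix expansions gives Kronecker's observation:
\begin{itemize}
\item[(K)] The map $h\mapsto\ov{h}$ is injective on the monomials whose degrees in $T_j$ and in $Y_j$ are less than $s_{j+1}/s_j$ for all $j<l$. Hence it is injective on their span.
\end{itemize}

\begin{defn}[Presentation]
A presentation of length $l$ consists of powers $s_0,\dots,s_l$ of $p$ with $s_{j+1}\geq3s_j$, and of a primitive vector $G=(G_1,G_2,G_3)\in R_l^3$, such that
\begin{enumerate}
\item $G_1$ and $G_2$ contain none of the variables $T_j$,
\item for each $j<l$, $G$ has total degree at most $1$ in $(T_j,Y_j)$ and $\partial_{T_j}G_3\neq0$,
\item $\ov{G}$ is a non-zero $E$-multiple of $(1,-\lambda,-\psi)$.
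\end{enumerate}
\end{defn}

Clearing the denominators in $(1,-\lambda,-\psi)$ gives a presentation of length $0$ with $s_0=1$.

We note two properties of any presentation. First, by (K) there is no cancellation in $\ov{G}$. So $\deg\ov{h}\leq\delta$ for every iterated Hasse derivative $h$ of an entry of $G$. Second, for each $i$ we have the identity
\begin{equation}\label{eq:polar}
G\bigl(a_i^{s_0}+Y_0b_i^{s_0},Y_0,\;\dots,\;a_i^{s_l}+Y_lb_i^{s_l},Y_l\bigr)\cdot(\alpha_i,\beta_i,1)=0
\end{equation}
in $K[Y_0,\dots,Y_l]$. Indeed, the left hand side has degree at most $1$ in each $Y_j$ with $j<l$, and by \eqref{eq:psi} it vanishes after the substitution $Y_j=Y^{s_j}$.

\begin{lem}\label{lem:linear}
Let $G$ be a presentation of length $l$ and let $j\leq l$. Suppose that $\partial_{T_j}G$ and $\partial_{Y_j}G$ are not both zero, which is automatic for $j<l$. Then
\[
c_j=\partial_{T_j}G_3\qquad\text{and}\qquad \Delta_j=G_1\,\partial_{Y_j}G_2-G_2\,\partial_{Y_j}G_1
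\]
are non-zero, and there are $A_j\in E^*$ and $C_j\in E[T]$ with $\deg C_j\leq\delta$ such that
\begin{equation}\label{eq:linear}
\ov{c_j}(\x)\,\vb^{s_j}=A_j\be+C_j(\x).
\end{equation}
Moreover, if $j\geq1$, then $s_j\geq4s_{j-1}$.
\end{lem}
\begin{proof}
We differentiate \eqref{eq:polar} with respect to $Y_j$ and then substitute. This gives
\begin{equation}\label{eq:order1}
\ov{\partial_{Y_j}G}(\x)\cdot\vP+\ov{c_j}(\x)\,\vb^{s_j}=\0.
\end{equation}
Suppose that $c_j=0$. By Lemma \ref{lem:quad}(2), the cross product $G\times\partial_{Y_j}G$ vanishes after substitution. It has degree at most $2$ in each pair of variables other than the last, so it is zero by (K). As $G$ is primitive, $\partial_{Y_j}G$ is a polynomial multiple of $G$, and comparing degrees in $Y_j$ gives $\partial_{Y_j}G=0$. This contradicts the hypothesis. So $c_j\neq0$, and $\ov{c_j}\neq0$ by (K).

Substituting $\al=\lambda\be+\psi(\x)$ in \eqref{eq:order1} gives \eqref{eq:linear} with $A_j=-\ov{\Delta_j}/\ov{G_1}$. By Lemma \ref{lem:small}, $A_j\neq0$.

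Finally suppose that $s_j<4s_{j-1}$. Then $p=3$ and $s_j=3s_{j-1}$. By \eqref{eq:linear} for $j-1$ and for $j$, the polynomial
\[
\ov{c_j}\,(A_{j-1}g+C_{j-1})^3-\ov{c_{j-1}}^{\,3}\,(A_jg+C_j)
\]
has $M$ roots. The degree of the first term is at least $3\deg g$ and less than $3d+4\delta\leq M$. The degree of the second is at most $3\delta+\deg g<3\deg g$. This is a contradiction.
\end{proof}

The next lemma is the main step.

\begin{lem}\label{lem:step}
Let $G$ be a presentation of length $l$ such that $\partial_{T_l}G$ and $\partial_{Y_l}G$ are not both zero. Then $s_l\leq\delta$ and there is a presentation of length $l+1$.
\end{lem}
\begin{proof}
Put $c=c_l$ and $s=s_l$. By Lemma \ref{lem:linear}, $G_3$ contains $T_l$, so $s\leq\delta$. By the same lemma all the ratios $s_{j+1}/s_j$ are at least $4$. Hence (K) applies to products of three entries of $G$ or of its derivatives. In this proof $h'$ and $h^{(2)}$ stand for $\partial_{Y_l}h$ and $\partial^{(2)}_{Y_l}h$, and $e_3=(0,0,1)$.

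\medskip
\emph{The second derivatives of $G/c$ vanish.} Put $e=\partial_{T_l}^{(2)}G_3$. The second Hasse derivative of \eqref{eq:polar} with respect to $Y_l$ gives
\begin{equation}\label{eq:order2}
\ov{G^{(2)}}(\x)\cdot\vP+\ov{c'}(\x)\,\vb^{s}+\ov{e}(\x)\,\vb^{2s}=\0.
\end{equation}
We multiply by $\ov{c}(\x)^2$ and we use \eqref{eq:psi} and \eqref{eq:linear}. The result is a relation as in Lemma \ref{lem:quad}(1), in which the coefficient of $\be^2$ is $A_l^2\,\ov{e}$. Thus $\ov{e}=0$, and $e=0$ by (K). It follows that $\partial_{T_l}c=2e=0$ and $\partial^{(2)}_{T_l}c=\partial_{T_l}e=0$. Therefore
\begin{equation}\label{eq:T}
\partial_{T_l}(G/c)=e_3,\qquad\partial_{T_l}^{(2)}(G/c)=0.
\end{equation}
Eliminating $\vb^s$ between \eqref{eq:order1} and \eqref{eq:order2}, we get $\ov{(cG^{(2)}-c'G')}(\x)\cdot\vP=\0$. By Lemma \ref{lem:quad}(2) and (K), we have $(cG^{(2)}-c'G')\times G=0$. Since
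\[
(G/c)^{(2)}=(cG^{(2)}-c'G')/c^2+(1/c)^{(2)}\,G,
\]
there is a rational function $\nu$ with $(G/c)^{(2)}=\nu\,G/c$. We apply $\partial_{T_l}$ to this equation and use \eqref{eq:T}. As $G_1\neq0$, the first coordinate gives $\partial_{T_l}\nu=0$. The third coordinate then gives $\nu=0$. So
\begin{equation}\label{eq:Y}
(G/c)^{(2)}=0.
\end{equation}

Put $V_1=(G/c)'$ and $V_0=G/c-Y_lV_1-T_le_3$. By \eqref{eq:T} and \eqref{eq:Y}, both vectors are killed by $\partial_{T_l}$, $\partial_{Y_l}$, $\partial^{(2)}_{T_l}$ and $\partial^{(2)}_{Y_l}$. Let $r=p$ if $p$ is odd and $r=4$ if $p=2$. Then the entries of $V_0$ and $V_1$ lie in the field of fractions of
\[
S=K[T_0,Y_0,\dots,T_{l-1},Y_{l-1},T_l^r,Y_l^r].
\]
Let $h\in S$ be their least common denominator and put $w=h/c$. Then
\begin{equation}\label{eq:wG}
wG=hV_0+Y_l\,hV_1+T_l\,he_3 .
\end{equation}
The right hand side is polynomial and $G$ is primitive, so $w\in R_l$.

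\medskip
\emph{The factor $w$ depends only on $Y_l$.} The element $h$ and the entries of $hV_0$ and $hV_1$ have no common factor in $S$. They have none in $R_l$ either, because $S$ contains all the $r$-th powers. Now $h=wc$ and $hV_1=w'G+wG'$. With \eqref{eq:wG}, this shows that a common factor of $w$ and $w'$ would divide all of them. So $w$ and $w'$ are coprime. In particular $w$ is squarefree, and no prime factor $\varpi$ of $w$ divides $\varpi'$.

If $z=\varpi^jz_0\in S$ with $0<j<r$, then $0=\partial^{(j)}_{Y_l}z\equiv(\varpi')^jz_0\pmod{\varpi}$, so $\varpi$ divides $z_0$. Hence every element of $S$ which is divisible by $w$ is divisible by $w^r$. This applies to $wc=h$. It also applies to $w^2\Delta_l$, which by \eqref{eq:wG} is a $2\times2$ minor of $(hV_0,hV_1)$. Since $r\geq3$, we obtain
\[
w^2\mid c\qquad\text{and}\qquad w\mid\Delta_l.
\]
Both $c$ and $\Delta_l$ are non-zero. The first has degree at most $1$ in each variable of index less than $l$, and the second does not contain $T_l$. Therefore $w\in K[Y_l]$.

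\medskip
\emph{The new presentation.} In $h$, $hV_0$ and $hV_1$, we replace $T_l^r$ and $Y_l^r$ by new variables $T_{l+1}$ and $Y_{l+1}$, and we put $s_{l+1}=rs_l$. Since $w\in K[Y_l]$, the right hand side of \eqref{eq:wG} becomes a vector in $R_{l+1}^3$ which satisfies the three conditions of the definition. The greatest common divisor of its entries divides the first entry, so it contains no $T_j$. Dividing by it preserves the three conditions and gives a presentation of length $l+1$.
\end{proof}

\begin{thm}\label{thm:additive}
The interpolation polynomial $f$ is additive.
\end{thm}
\begin{proof}
Suppose that a presentation $G$ of length $l$ contains $T_l$ or $Y_l$. As long as $G$ is a polynomial in $T_l^p$ and $Y_l^p$, we rename these as $T_l$ and $Y_l$ and we replace $s_l$ by $ps_l$. After finitely many such changes Lemma \ref{lem:step} applies. It gives $3^l\leq s_l\leq\delta$ and a presentation of length $l+1$. Starting from length $0$, we therefore reach a presentation $G$ which does not contain its last pair of variables.

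Let $l$ be its length and let $j<m<l$. Differentiating \eqref{eq:polar} with respect to $Y_j$ and $Y_m$ gives
\[
\ov{\partial_{Y_j}\partial_{Y_m}G}(\x)\cdot\vP+\ov{\partial_{Y_m}c_j}(\x)\,\vb^{s_j}+\ov{\partial_{Y_j}c_m}(\x)\,\vb^{s_m}+\ov{\partial_{T_m}c_j}(\x)\,\vb^{s_j+s_m}=\0.
\]
We multiply by $\ov{c_j}(\x)\,\ov{c_m}(\x)$ and we use \eqref{eq:psi} and \eqref{eq:linear}. Again we get a relation as in Lemma \ref{lem:quad}(1), and the coefficient of $\be^2$ is $A_jA_m\,\ov{\partial_{T_m}c_j}$. By (K), it follows that $\partial_{T_j}\partial_{T_m}G_3=0$.

So $G_3$ has total degree at most $1$ in $T_0,\dots,T_{l-1}$. Hence $\psi$ is the sum of an additive polynomial and an element of $E$, and so is $f=f_1(T-\psi^t)$. Finally $f(0)=0$ because $(0,0)\in U$.
\end{proof}

\section{Sets with few directions}\label{sec:6}
It remains to find the subfield. The next lemma says that $\va$ and $\vb$ lie in a Gabidulin code with evaluation points $\x$, and it bounds the dimension of the $q$-system.

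\begin{lem}\label{lem:subfield}
There is a power $q>1$ of $p$ such that all the exponents of $f$ are powers of $q$, and such that $n=\dim_{\Fq}\langle U\rangle_{\Fq}$ satisfies $q^{n-1}\leq d$.
\end{lem}
\begin{proof}
Consider the $K$-linear code
\[
\W=\{\vv\in K^M\colon f_{\vv}\text{ is additive of degree at most }d\}.
\]
It contains $\vb$ by Theorem \ref{thm:additive}, and it contains $\va$ since $f_{\va}=T-Yf$. Let $I$ be the set of exponents greater than $1$ which occur in some $f_{\vv}$ with $\vv\in\W$. Then $d\in I$, and we put $q=\min I$.

For $\vv\in\W$, choose $\kappa_{\vv}\in E$ such that $\chi_{\vv}=f_{\vv}-\kappa_{\vv}f$ has no linear term. Each exponent in $I$ occurs in some $\chi_{\vv}$. Indeed, if it occurs in $f$, then it occurs in $\chi_{\va}=T-f/f_1$, and otherwise it is not affected by the subtraction. Since $\chi_{\vv}\in E[T^q]$, Lemma \ref{lem:root} gives $\kappa_{\vv}=\mu_{\vv}^q$ and $\chi_{\vv}=\eta_{\vv}^q$, where $\eta_{\vv}$ is additive of degree at most $d/q$. Thus
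\begin{equation}\label{eq:roots}
\vv^{1/q}-\mu_{\vv}\vb^{1/q}=\eta_{\vv}(\x).
\end{equation}
Take first $\vv$ such that $T^q$ occurs in $\chi_{\vv}$. Then $\partial_T\eta_{\vv}\in E^*$, and differentiating \eqref{eq:roots} gives
\[
-(\partial_Y\mu_{\vv})\,\vb^{1/q}=(\partial_Y\eta_{\vv}+f\,\partial_T\eta_{\vv})(\x).
\]
The polynomial on the right is additive of degree exactly $d<M$. So $\partial_Y\mu_{\vv}\neq0$ and $\vb^{1/q}\in\W$. Now \eqref{eq:roots} shows that $\vv^{1/q}\in\W$ for every $\vv\in\W$.

It also shows that $\eta_{\vv}=f_{\vv^{1/q}}-\mu_{\vv}f_{\vb^{1/q}}$ has all its exponents in $I\cup\{1\}$. Hence $e/q\in I\cup\{1\}$ for every $e\in I$, and so $I$ consists of powers of $q$.

Write $d=q^m$. Words of $K^M$ which are independent over $K$ remain independent over $E$, and $\W$ lies in the $E$-span of $\x,\x^q,\dots,\x^{q^m}$. Therefore $\dim_K\W\leq m+1$. Proposition \ref{pro:support}, applied to the matrix with rows $\va$ and $\vb$, gives $n\leq m+1$.
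\end{proof}

\begin{lem}\label{lem:same}
With $q$ as in Lemma \ref{lem:subfield}, the $q$-system $X=\langle U\rangle_{\Fq}$ satisfies $L_X=D(U)$.
\end{lem}
\begin{proof}
Clearly $D(U)\subset L_X$. Let $(a,b)\in X$ be non-zero. Since $f$ is $\Fq$-linear, we have $f(a+Yb)=b$. If $b=0$, then Lemma \ref{lem:degree} gives $0=f(a)=aY^{-1}+O(Y^{-2})$, which is impossible. So $b\neq0$, and we put $y=-a/b$. If $y\notin D(U)$, then all the $f_j$ are regular at $y$. Evaluating $f(a+Yb)=b$ at $Y=y$ then gives $b=0$, a contradiction.
\end{proof}

We now drop the standing assumptions and state the classification.

\begin{thm}\label{thm:main}
Let $\F$ be a field of characteristic $p$. Let $U\subset\F^k$ be a finite set which is not contained in a line, and put $N=|D(U)|$. Suppose that
\[
|U|\geq\gamma_p\,(N-1).
\]
Then $p>0$ and there is a finite subfield $\Fq$ of $\F$ such that the $q$-system $X=\langle U-U\rangle_{\Fq}$ and its dimension $n$ satisfy
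\begin{enumerate}
\item $D(U)=L_X$,
\item $q^{n-1}+1\leq N\leq (q^n-1)/(q-1)$.
\end{enumerate}
Conversely, let $X$ be a $q$-system of dimension $n$ with $|L_X|>q^{n-1}$. Then every subset $U$ of a coset of $X$ with $|U|\geq\gamma_p(|L_X|-1)$ satisfies $D(U)=L_X$.
\end{thm}
\begin{proof}
After a translation we may assume that $\0\in U$. Let $\pi$ be as in Proposition \ref{pro:plane}. The set $\pi(U)$ has $|U|$ points and $N$ directions, and it satisfies the standing assumptions of Section \ref{sec:4}. By Lemma \ref{lem:first}, $p>0$.

Let $q$ be given by Lemma \ref{lem:subfield} and let $X$ be the $\Fq$-span of $U$ in $\ov{\F}^k$. Then $\pi$ maps $X$ bijectively onto the $\Fq$-span of $\pi(U)$. So $q^{n-1}\leq d\leq N-1$. By Lemma \ref{lem:same} and Proposition \ref{pro:plane}, every non-zero vector of $X$ is proportional to a difference of two points of $U$.

Take independent $u,u'\in U$ and let $\xi\in\Fq$. The vector $u+\xi u'$ is proportional to a non-zero vector of $\F^k$, and this vector lies in the $\F$-span of $u$ and $u'$. Hence $\xi\in\F$. So $\Fq\subset\F$, $X\subset\F^k$ and $L_X=D(U)$. The upper bound on $N$ is the number of one-dimensional $\Fq$-subspaces of $X$.

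The converse follows from Proposition \ref{pro:dense}.
\end{proof}

\begin{rem}
An algebraically closed field has arbitrarily large subgroups $H$ as in Remark \ref{rem:triangle}. So in no characteristic can $\gamma_p$ be replaced by a constant smaller than $2$.
\end{rem}

\section{Applications}\label{sec:7}
We first return to finite planes.

\begin{cor}\label{cor:finite}
Let $Q$ be a non-prime power of $p$ and let $q_0$ be the order of the largest proper subfield of $\F_Q$. If $U\subset\F_Q^2$ is not collinear and $|U|\leq Q$, then
\[
|D(U)|\geq\frac{|U|}{\max\{q_0,\gamma_p\}}+1.
\]
\end{cor}
\begin{proof}
We may assume that Theorem \ref{thm:main} applies. If $q=Q$, then $|D(U)|=Q+1$. Otherwise $|U|\leq q^n\leq q_0(|D(U)|-1)$.
\end{proof}

For $q_0\geq4$ the bound is attained by $U=W\times\F_{q_0}$, where $W$ is any non-zero proper $\F_{q_0}$-subspace of $\F_Q$. If $Q=p^h$ with $h$ prime and $p\geq5$, then it reads $|D(U)|\geq|U|/p+1$, whereas the denominator in \cite{Don21} grows exponentially with $h$.

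Next, for a finite set $A\subset\F$ we consider the ratio set
\[
R(A)=\left\{\frac{a_1-a_2}{a_3-a_4}\colon a_1,a_2,a_3,a_4\in A,\ a_3\neq a_4\right\}.
\]
Since the work of Bourgain, Katz and Tao \cite{BKT04}, it has been a standard tool for sum-product estimates. For prime fields, see \cite{DSW21}.

\begin{cor}\label{cor:ratio}
Let $A$ be a finite subset of an arbitrary field, with $|A|\geq16$. Then either $R(A)$ is a finite subfield, or $|R(A)|\geq|A|^{3/2}$.
\end{cor}
\begin{proof}
The set $U=A\times A$ determines $|R(A)|+1$ directions. If $|R(A)|\geq|A|^2/4$,  we are done. Otherwise Theorem \ref{thm:main} applies with $X=W\times W$, where $W=\langle A-A\rangle_{\Fq}$. It gives
\begin{equation}\label{eq:ratio}
R(A)=R(W)\supset\Fq\qquad\text{and}\qquad|R(A)|\geq|W|^2/q.
\end{equation}
If $\dim_{\Fq}W=1$, then $R(A)=\Fq$. Otherwise $q\leq|W|^{1/2}$, and $|R(A)|\geq|W|^{3/2}\geq|A|^{3/2}$.
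\end{proof}

This bound is attained. Take $A=\Fq+\Fq\theta$, where $\theta$ has degree at least $4$ over $\Fq$. Then $R(A)$ consists of $\Fq$ and the $q^3-q$ images of $\theta$ under $PGL_2(\Fq)$. It has $|A|^{3/2}$ elements and it is not a field.

Finally we consider cliques in generalized Paley graphs. Over prime fields, Hanson and Petridis \cite{HP21} bound the clique number by about the square root of the degree of the graph. Extensions to $\F_Q$ under arithmetic conditions on the parameters are given in \cite{Yip21}. The following bound has a larger constant, but it holds in every field and depends only on the subfields that are present.

\begin{cor}
Let $H$ be a finite subgroup of $\F^*$. Let $q_H$ be the order of the largest subfield contained in $H\cup\{0\}$, with $q_H=0$ if there is none. If $A-A\subset H\cup\{0\}$, then
\[
|A|^2\leq\max\{q_H,\gamma_p\}\,(|H|+1).
\]
\end{cor}
\begin{proof}
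We have $R(A)\subset H\cup\{0\}$. If $|A|^2>\gamma_p(|H|+1)$, then Theorem \ref{thm:main} applies to $A\times A$. By \eqref{eq:ratio}, we get $q\leq q_H$ and $|A|^2\leq q\,(|H|+1)$.
\end{proof}

\section{Conclusion}
We have shown that a set with few directions is a dense subset of a coset of a $q$-system, and that its directions form the linear set of this $q$-system. This extends the structure theorem for $Q$ points in $\F_Q^2$ to any number of points over any field.

Our threshold is not exact. The range $2(N-1)\leq|U|<\gamma_p(N-1)$ is left open, and so for $|U|=Q$ in $\F_Q^2$ Theorem \ref{thm:ball} remains stronger than Theorem \ref{thm:main}. We expect that the constant $2$ works in every characteristic. It would also be interesting to describe the sets just beyond this threshold, where the multiplicative example of Remark \ref{rem:triangle} appears.

\begin{thebibliography}{99}
\bibitem{Bal03} S. Ball, The number of directions determined by a function over a finite field, J. Combin. Theory Ser. A 104 (2003), 341--350.
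\bibitem{BBBSS99} A. Blokhuis, S. Ball, A. E. Brouwer, L. Storme and T. Sz\H{o}nyi, On the number of slopes of the graph of a function defined on a finite field, J. Combin. Theory Ser. A 86 (1999), 187--196.
\bibitem{BKT04} J. Bourgain, N. Katz and T. Tao, A sum-product estimate in finite fields, and applications, Geom. Funct. Anal. 14 (2004), 27--57.
\bibitem{DSW21} D. Di Benedetto, J. Solymosi and E. P. White, On the directions determined by a Cartesian product in an affine Galois plane, Combinatorica 41 (2021), 755--763.
\bibitem{Don21} D. Dona, Number of directions determined by a set in $\F_q^2$ and growth in $\mathrm{Aff}(\F_q)$, Discrete Comput. Geom. 66 (2021), 1415--1428.
\bibitem{FST13} Sz. L. Fancsali, P. Sziklai and M. Tak\'ats, The number of directions determined by less than $q$ points, J. Algebraic Combin. 37 (2013), 27--37.
\bibitem{Gab85} E. M. Gabidulin, Theory of codes with maximum rank distance, Probl. Inf. Transm. 21 (1985), 1--12.
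\bibitem{HP21} B. Hanson and G. Petridis, Refined estimates concerning sumsets contained in the roots of unity, Proc. London Math. Soc. 122 (2021), 353--358.
\bibitem{JP17} R. Jurrius and R. Pellikaan, On defining generalized rank weights, Adv. Math. Commun. 11 (2017), 225--235.
\bibitem{Ran20} T. H. Randrianarisoa, A geometric approach to rank metric codes and a classification of constant weight codes, Des. Codes Cryptogr. 88 (2020), 1331--1348.
\bibitem{Red73} L. R\'edei, Lacunary Polynomials over Finite Fields, North-Holland, Amsterdam, 1973.
\bibitem{SV86} K.-O. St\"ohr and J. F. Voloch, Weierstrass points and curves over finite fields, Proc. London Math. Soc. 52 (1986), 1--19.
\bibitem{Szi08} P. Sziklai, On small blocking sets and their linearity, J. Combin. Theory Ser. A 115 (2008), 1167--1182.
\bibitem{Szi26a} P. Sziklai, Functions determining few direction: the final missing case, arXiv:2610.28002, 2026.
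\bibitem{Szi26b} P. Sziklai, The linearity conjecture, arXiv:2610.30503, 2026.
\bibitem{Szo99} T. Sz\H{o}nyi, Around R\'edei's theorem, Discrete Math. 208/209 (1999), 557--575.
\bibitem{Yip21} C. H. Yip, On the directions determined by Cartesian products and the clique number of generalized Paley graphs, Integers 21 (2021), Paper A51.
\end{thebibliography}

\end{document}
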